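\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmA}{Theorem}\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{hypA}{Hypothesis A}
\theoremstyle{definition}\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\C{\mathbf C}\def\A{\mathbf A}\def\FF{\mathbb F}
\def\fl{\mathfrak l}\def\fm{\mathfrak m}\def\fh{\mathfrak h}\def\fsl{\mathfrak{sl}}
\def\Sg{\varSigma}\def\ol{\overline}\def\ot{\otimes}\def\x{\times}\def\uf{\varpi}
\def\half{\tfrac12}\def\La{L^{\mathrm{alg}}}\def\cP{\mathcal P}\def\one{\mathbf 1}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\rec}{rec}
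\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\Nm}{N}
\newcommand{\MX}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title[Valuations of anticyclotomic Rankin-Selberg $L$-values]{Exact $p$-adic valuations of anticyclotomic Rankin-Selberg $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We construct integral anticyclotomic $p$-adic Rankin-Selberg $L$-functions for Hilbert modular forms of arbitrary conductor and prove an exact formula for their $\mu$-invariants. The odd prime $p$ may ramify in the totally real field, and the residual Galois representation is arbitrary. For a prime $\fl\nmid p$ of degree one, we determine the $p$-adic valuation of the central value for all but finitely many anticyclotomic twists of $\fl$-power conductor. In higher degree the statement for all but finitely many twists is false, and we prove a substitute. The main tool is a theorem on unipotent orbits in products of Hilbert modular varieties modulo $p$. It gives the Zariski density of CM points needed in Hida's method for every infinite set of conductors.
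\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
This article has two aims: (i) to compute the Iwasawa $\mu$-invariant of anticyclotomic $p$-adic Rankin-Selberg $L$-functions, and (ii) to compute the $p$-adic valuation of central values along an anticyclotomic tower of conductor prime to $p$. Hsieh \cite{Hs} gave conditions for these numbers to vanish. We determine them without those conditions.

Let $F$ be a totally real field of degree $d$ with ring of integers $O$. Let $E/F$ be a CM extension with quadratic character $\tau$ and CM type $\Sg$. Let $\pi$ be a unitary cuspidal representation of $\GL_2(\A_F)$ with central character $\omega$, conductor $\mathfrak n$ and holomorphic weight $k\in\Z_{>0}[\Sg]$, all $k_\sigma$ having the same parity. Fix an odd prime $p$, identify $\C$ with $\C_p$, and assume throughout that
\begin{equation}\tag{ord}\text{$\Sg$ is $p$-ordinary.}\end{equation}
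Thus the places of $E$ above $p$ are partitioned into the set $\Sg_p$ induced by $\Sg$ and its conjugate $\ol\Sg_p$. Fix $\delta\in E$ such that $\ol\delta=-\delta$, $\im\sigma(\delta)>0$ for $\sigma\in\Sg$, and $2\delta$ generates the different $\mathcal D_F$ at all places above $p$.

Call a Hecke character $\chi$ of $E$ \emph{critical of weight} $m\in\Z_{\ge0}[\Sg]$ if $\chi|_{\A_F^\x}=\omega^{-1}$ and $\chi_\infty(z)=(z/|z|)^{k+2m}$. For such $\chi$ we put
\[\La(\chi)=\frac{\Gamma_\Sg(k+m)\Gamma_\Sg(m+1)}{(\im\delta)^{k+2m}(4\pi)^{k+2m+\Sg}}\cdot E_{\Sg_p}(\pi,\chi)\cdot\frac{L(\half,\pi_E\ot\chi)}{\Omega_E^{2(k+2m)}}.\]
Here $\Omega_E$ and its $p$-adic companion $\Omega_p$, which is a unit, are the CM periods of \cite{Hs}, and
\[E_{\Sg_p}(\pi,\chi)=\prod_{w\in\ol\Sg_p,\ w|v}\epsilon(\half,\pi_v\ot\chi_w,\psi_v)\,L(\half,\pi_v\ot\chi_w)^{-2}\,\omega_v^{-1}\chi_w^{-2}(-2\delta).\]
The following sign condition places us on the split quaternion algebra. It is automatic at $v\nmid\mathfrak n$.

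\begin{hypA}
At every finite place $v$ not split in $E$, the sign $\epsilon^*(\chi_v):=\epsilon(\half,\pi_{E_v}\ot\chi_v)\,\omega_v(-1)$ equals $+1$.
\end{hypA}

Let $R$ be the valuation ring of $\C_p$, let $\Gamma^-$ be the Galois group of the anticyclotomic $\Z_p^d$-extension of $E$, and put $\Lambda=R[[\Gamma^-]]$.

\begin{thmA}\label{A}
Let $\lambda$ be critical of weight $0$ and satisfy Hypothesis A. There is $\cP_\Sg(\pi,\lambda)\in\Lambda$ such that
\[\widehat\phi(\cP_\Sg(\pi,\lambda))^2=\Omega_p^{2(k+2m)}\La(\lambda\phi)\]
whenever the character $\widehat\phi$ of $\Gamma^-$ is the avatar of a Hecke character $\phi$ of infinity type $(m,-m)$ with $m\ge0$.
\end{thmA}

This was proved in \cite[Thm.\,A]{Hs}, extending \cite{BDP}, when the non-split part of $\mathfrak n$ is square-free. The element constructed there is $[\mathcal O_E^\x:O^\x]$ times ours, up to a unit.

Our formula for the $\mu$-invariant is built from local terms. For a unit-valued character $\Psi$ put $\mu_p(\Psi)=\inf_tv_p(\Psi(t)-1)$. Let $v$ be a finite non-split place. If $\pi_{E_v}$ is supercuspidal, put $\mu_v(\chi)=0$. Otherwise $\pi_{E_v}\ot\chi_v|\cdot|_{E_v}^{1/2}$ is a constituent of the normalized induction of two characters $\Psi_1,\Psi_2$ of $E_v^\x$, and we put
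\[\mu_v(\chi)=\frac12\sum_{i:\ \Psi_i\text{ ramified}}\mu_p(\Psi_i).\]
The Kirillov model of $\pi_v$ contains a $\chi_v^{-1}$-eigenvector $W_v$ for $E_v^\x$ whose normalized local period is $1$ (\S\ref{S3}). It is unique up to sign. Put
\[\mu_v^{\pm}(\chi)=\min_{\tau_v(a)=\pm1}v_p(W_v(a)),\qquad \mu(\chi)=\min_{\prod\varepsilon_v=1}\ \sum_{v}\mu_v^{\varepsilon_v}(\chi),\]
where $v$ runs over the finite non-split places, almost all signs $\varepsilon_v$ are $+1$, and the value $+\infty$ is allowed. We shall prove that $\min(\mu_v^+,\mu_v^-)=\mu_v$ and that
\begin{equation}\label{bounds}
\sum_v\mu_v(\chi)\le\mu(\chi)\le\sum_v\mu_v(\chi)+\eta(\pi),\qquad\eta(\pi):=\min_{g\in G_F\smallsetminus G_E}v_p(\Tr\rho_p(\pi)(g)).
\end{equation}
Here $\rho_p(\pi)$ is the $p$-adic Galois representation of $\pi$.

\begin{thmA}\label{B}
Under the hypotheses of Theorem \ref{A}, the $\mu$-invariant of $\cP_\Sg(\pi,\lambda)$ equals $\mu(\lambda)$. In particular it equals $\sum_v\mu_v(\lambda)$ if $\eta(\pi)=0$.
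\end{thmA}

We have $\eta(\pi)=0$ unless the semisimplified residual representation is isomorphic to its twist by $\tau$. For example, $\eta(\pi)=0$ if $\ol\rho_p(\pi)|_{G_E}$ is absolutely irreducible, or if some prime ramified in $E/F$ does not divide $\mathfrak n$. In \cite[Thm.\,B, Thm.\,6.2]{Hs} a criterion for $\mu=0$ is proved under three extra assumptions: the square-free condition, $p$ unramified in $F$, and $\ol\rho_p(\pi)|_{G_E}$ absolutely irreducible. Theorem \ref{B} removes all three and gives the value of $\mu$. It is the Rankin-Selberg counterpart of the formulas of Finis \cite{Fi} and Hsieh \cite{Hs2} for self-dual Hecke characters, where the invariants $\mu_p(\Psi)$ appear. When $\eta(\pi)>0$ the formula may also involve the larger of $\mu_v^\pm$, for which we give no closed form at bad places.

Next let $\fl$ be any prime of $F$ above a prime $\ell\ne p$. Let $\Gamma_\fl\simeq\Z_\ell^{[F_\fl:\Q_\ell]}$ be the Galois group of the maximal $\Z_\ell$-free anticyclotomic extension unramified outside $\fl$, and let $\mathfrak X_\fl$ be its group of finite order characters. Each $\phi\in\mathfrak X_\fl$ of large conductor has a sign $\varepsilon(\phi)$, equal to $+1$ if $\fl$ splits (\S\ref{SSl}). Define $\mu^\fl(\chi,\varepsilon)$ as we defined $\mu(\chi)$, but omitting $\fl$ and requiring $\prod\varepsilon_v=\varepsilon$. It satisfies \eqref{bounds} with $\fl$ omitted, so it equals $\sum_{v\ne\fl}\mu_v(\chi)$ if $\eta(\pi)=0$.

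\begin{thmA}\label{C}
Let $\chi$ be critical and satisfy Hypothesis A away from $\fl$.
\begin{enumerate}
\item For all but finitely many $\phi\in\mathfrak X_\fl$,
\begin{equation}\label{ineq}v_p(\La(\chi\phi))\ge2\mu^\fl(\chi,\varepsilon(\phi)).\end{equation}
\item Fix $c\ge0$. For all but finitely many $\phi$, equality holds for some $\phi'$ such that the conductor of $\phi'/\phi$ divides $\fl^{-c}\operatorname{cond}(\phi)$.
\item If $F_\fl=\Q_\ell$, equality holds for all but finitely many $\phi$.
\end{enumerate}
Assertion (3) is false in general when $[F_\fl:\Q_\ell]=2$.
\end{thmA}

A special case of (3), with valuation $0$, is stated as \cite[Thm.\,C]{Hs}. Its proof relies on a density theorem of Hida \cite{Hi1} in which Venkatesh later found a gap. Hida's correction \cite{Hi3} imposes an extra condition on the set of CM points. It recovers a Zariski dense set of characters and leaves the statement for all but finitely many characters open. Ohta \cite{Oh} has proved the density theorem for $F=\Q$. Burungale, He, Tian and Ye \cite{BHTY} have proved the analogue of (3) for self-dual Hecke characters when $p\nmid6D_F$, by passing to a definite quaternion algebra and using Ratner's theorem. For the definite case see also \cite{CV,Hu}.

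We work directly on the Hilbert modular variety. Let $I$ be the Igusa tower over $\FF=\ol{\mathbb F}_p$ with full level structure away from $p$, and let $A_z$ be the abelian variety attached to $z\in I(\FF)$ (\S\ref{S4}). The matrices $n(u)=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$ with $u\in F_\fl$ act diagonally on $I^r$.

\begin{thmA}\label{D}
For every closed subset $Y\subsetneq I^r$ there are integers $M,B$ and a finite set $\mathcal A$ of abelian varieties with $O$-action with the following property. Suppose that $z\in I^r(\FF)$ and $z\,n(u)\in Y$ for all $u\in\fl^{-M}O_\fl$. Then either some $A_{z_i}$ is isomorphic to a member of $\mathcal A$, or there is an $O$-linear isogeny $A_{z_i}\to A_{z_j}$ of degree at most $B$ with $i\ne j$.
\end{thmA}

To prove it, we show that the stabilizer of a suitable subvariety is open and unbounded in $\SL_2(F_\fl)^r$, and that every $\SL_2(F_\fl)$-orbit in $I$ is dense. The use of monodromy and Serre-Tate coordinates for Hecke-stable subvarieties goes back to Chai \cite{Ch1,Ch2}; compare also Edixhoven \cite{Ed} in characteristic zero. The same argument extends Hida's linear independence theorem \cite{Hi2} to ramified $p$. That extension is closely related to Jiang's Ax-Lindemann theorem for products \cite{Ji}, which we do not use. Our deduction of Theorems \ref{A}--\ref{C} follows the strategy of Hida and Hsieh, including Sinnott's averaging over Frobenius conjugates \cite{Si}. Its new local ingredient is the valuation of the toric vector in an arbitrary representation.

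The paper is arranged as follows. In \S\ref{S1} and \S\ref{S2} we fix notation and recall Waldspurger's formula. The local computations occupy \S\ref{S3}. After a review of the Igusa tower in \S\ref{S4}, we prove Theorem \ref{D} in \S\ref{S5}. Theorems \ref{A}, \ref{B} and \ref{C} are proved in \S\ref{S6}, \S\ref{S7} and \S\ref{S8}.

\section{Notation and definitions}\label{S1}
Let $\fm$ be the maximal ideal of $R$. We write $a\sim b$ if $a\in R^\x b$. For a $\C_p$-valued function $h$, let $v_p(h)$ be the infimum of the valuations of its values. The Kirillov functions to which we apply this have values in a compact subset of $\C_p$, so these infima are attained.

Write $\A=\A_F$, $O_p=O\ot\Z_p$, $D=\delta^2$ and $\mathbf d(a)=\operatorname{diag}(a,1)$. We regard $E$ as a subalgebra of $M_2(F)$ through
\[x+y\delta\longmapsto\MX x{yD}yx.\]
For $J=\mathbf d(-1)$ we have $Jt=\ol tJ$ for $t\in E$.

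Let $T=E^\x/F^\x$, viewed as a torus over $F$. Let $T_v^0$ be the maximal compact subgroup of $T_v$, and put $T^0=\prod_{v<\infty}T_v^0$. The map $\alpha\mapsto\alpha/\ol\alpha$ identifies $T(F)\cap T^0$ with the group $\boldsymbol\mu_E$ of roots of unity in $E$, whose order we denote by $w_E$. We identify $O_p^\x$ with $T_p^0$ by placing a unit at the components in $\ol\Sg_p$, and put $\mathcal E=T(F)\cap T_p^0\subset O_p^\x$.

The additive character $\psi$ and the measures are those of \cite[\S1]{Hs}. Additive measures are self-dual, $d^\x x=\zeta_v(1)dx/|x|$, and $T_v$ has the quotient measure. Let $q_v$ be the residue cardinality at a finite place $v$. Up to a power of $q_v^{1/2}$,
\begin{equation}\label{dt}
dt=L(1,\tau_v)\frac{dx}{|x^2-D|}\quad(t=x+\delta),\qquad dt=L(1,\tau_v)\frac{dy}{|1-y^2D|}\quad(t=1+y\delta).
\end{equation}
We have $\operatorname{vol}(T_v^0)\sim1$ for all $v\nmid p$, including the archimedean places. At finite $v\nmid p$, the character $\chi_v$ is unit-valued, and so are the inducing characters of $\pi_v$ if there are any \cite[\S3.2]{Hs}.

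Let $S$ be the set of places above $p$, or $S=\{\fl\}$, and put $G_S=T(F)\backslash T(\A_f)/\prod_{v\notin S}T_v^0$. By class field theory, the quotient of $G_S$ by its finite torsion subgroup is $\Gamma^-$, respectively $\Gamma_\fl$.

\begin{lm}\label{tors}
If $b\in T(\A_f)$ has trivial $S$-component and finite order in $G_S$, then $b\in\prod_{v\notin S}T_v^0$.
\end{lm}
\begin{proof}
Write $b^h=\alpha t$ with $\alpha\in T(F)$ and $t\in\prod_{v\notin S}T^0_v$. The $S$-component gives $\alpha=1$, and each $T_v/T_v^0$ is torsion-free.
\end{proof}

\section{Waldspurger formula}\label{S2}
For finite $v$ we realize $\pi_v$ in its Kirillov model, with the non-degenerate symmetric pairing
\[\pair{W}{W'}=\int_{F_v^\x}W(a)W'(a)\omega^{-1}(a)\frac{da}{|a|}.\]
By \cite[\S2.2]{Hs}, the adjoint of $\pi(g)$ is $\pi(g^*)$, where $g^*=\det(g)Jg^{-1}J$. Note that $t^*=t$ for $t\in E_v^\x$. The normalized local period is
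\[P^\natural(W,\chi_v)=\frac{L(1,\tau_v)}{L(\half,\pi_{E_v}\ot\chi_v)}\int_{T_v}\pair{\pi(t)W}{W}\chi_v(t)\,dt.\]
For a cusp form $\varphi\in\pi$ with Whittaker function $\prod W_v$, Waldspurger's formula (\cite{Wa}, \cite[Prop.\,2.1]{Hs}) reads
\begin{equation}\label{Wald}
\Big(\int_{T(F)\backslash T(\A)}\varphi(t)\chi(t)\,dt\Big)^2=L(\half,\pi_E\ot\chi)\cdot P_\infty\cdot\prod_{v<\infty}P^\natural(W_v,\chi_v),
\end{equation}
where $P_\infty$ is the product of the archimedean periods.

Put $\varsigma_\infty=\mathbf d(\im\delta)$. For split $v=w\ol w$ put $\varsigma_v=(2\delta_w)^{-1}\left(\begin{smallmatrix}d_v\delta_w&-\delta_w\\d_v&1\end{smallmatrix}\right)$, where $d_v$ generates the different. Then $\varsigma_v^{-1}t\varsigma_v=\operatorname{diag}(t_w,t_{\ol w})$. For $v|p$ we take $w\in\ol\Sg_p$ and $d_v=2\delta_w$, so that $\det\varsigma_v=1$. We use the following computations of Hsieh \cite[\S3.6, Prop.\,3.3, Lemma 3.4, Prop.\,3.5]{Hs}, which hold for any ramification of $\pi_v$ and $\chi_v$.
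\begin{itemize}
\item[(W1)] Let $W_k$ be the holomorphic vector, $W_k(\mathbf d(a))=a^{k/2}e^{-2\pi\Tr a}$ for $a\gg0$, and let $\widetilde V_+$ be the normalized raising operator. Then $\pi(\varsigma_\infty)\widetilde V_+^mW_k$ is a $\chi_\infty^{-1}$-eigenvector, with
\[P_\infty=8^d\,\Gamma_\Sg(k+m)\Gamma_\Sg(m+1)(4\pi)^{-k-2m-\Sg}.\]
\item[(W2)] For split $v\nmid p$ there is an $R$-valued $W_v^\flat\in\pi_v$ with $W_v^\flat(1)=1$, spherical for almost all $v$, such that $\pi(\varsigma_v)W_v^\flat$ is a $\chi_v^{-1}$-eigenvector for $\mathcal O_{E_v}^\x$. For unramified characters $\phi_v$ of $T_v$,
\[P^\natural(\pi(\varsigma_v)W_v^\flat,\chi_v\phi_v)=C_v\,\phi_w(\uf_v)^{n_v},\]
where $C_v\in R^\x$ and $n_v$ is the conductor exponent of $\pi_v\ot\chi_w$.
\item[(W3)] For $v|p$ let $W^\flat_v=\one_{O_v^\x}\chi_w^{-1}$. Then $\pi(\varsigma_v)W_v^\flat$ is a $\chi_v^{-1}$-eigenvector for $\mathcal O_{E_v}^\x$, and
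\[\prod_{v|p}P^\natural(\pi(\varsigma_v)W_v^\flat,\chi_v)=E_{\Sg_p}(\pi,\chi)\operatorname{vol}(T_p^0)^2.\]
\end{itemize}

\section{Toric period integrals}\label{S3}
In this section $v\nmid p$ is a finite place, and we drop it from the notation.

\subsection{The non-split places}
Suppose that $E$ is a field. By the theorem of Tunnell and Saito \cite{Tu,Sa}, $\pi|_{E^\x}$ is the multiplicity-free sum of the characters $\chi'^{-1}$ with $\chi'|_{F^\x}=\omega^{-1}$ and $\epsilon^*(\chi')=+1$. These lines are mutually orthogonal. Under Hypothesis A there is therefore a $\chi^{-1}$-eigenvector $W=W_v$ with $P^\natural(W,\chi)=1$. Since $\operatorname{vol}(T)\sim1$,
\begin{equation}\label{norm}
L(1,\tau)\pair WW\sim L(\half,\pi_E\ot\chi).
\end{equation}

\begin{lm}\label{FT}
Let $\Psi$ be a unit-valued character of $E^\x$, put $h(x)=\Psi^{-1}(x+\delta)$, and let
\[\widehat h(a)=\lim_{n\to\infty}\int_{\uf^{-n}O}h(x)\psi(-ax)\,dx\qquad(a\in F^\x).\]
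Then $v_p(\widehat h)=\mu_p(\Psi)$.
\end{lm}
\begin{proof}
Balls have unit volume. So the Fourier transform identifies the $R$-valued Schwartz functions vanishing at $0$ with the $R$-valued Schwartz functions of integral $0$. Testing against them gives $v_p(\widehat h)=\inf_{x,x'}v_p(h(x)-h(x'))$, which is at least $\mu_p(\Psi)$.

Conversely, suppose that $h$ is constant modulo an ideal of $R$. We have $h(x)=\Psi^{-1}(x)$ for large $|x|$. Hence $\Psi\equiv1$ on $F^\x$ and the constant is $1$. Thus $\Psi\equiv1$ on $E^\x=F^\x\cup F^\x(F+\delta)$.
\end{proof}

\begin{prop}\label{local}
We have $v_p(W)=\mu_v(\chi)$.
\end{prop}
\begin{proof}
\emph{The non-supercuspidal case.} Let $\pi$ be the generic constituent of the normalized induction $I(\xi_1,\xi_2)$, with $\xi_1/\xi_2=|\cdot|$ if $\pi$ is special. Then $\Psi_i=\chi\cdot(\xi_i|\cdot|^{1/2})\circ\Nm$ and $\Psi_1(t)\Psi_2(\ol t)=|t|_E$. In the special case $\Psi_2$ is a character of $T$, and Hypothesis A says that $\Psi_2\ne1$, so $L(0,\Psi_2)\in\{1,\half\}$. In all cases,
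\[L(\half,\pi_E\ot\chi)\sim L(0,\Psi_1)L(0,\Psi_2).\]

The group $\GL_2(F)$ is the product of the Borel subgroup and $E^\x$. So each of $I(\xi_1,\xi_2)$ and $I(\xi_2,\xi_1)$ has a unique $\chi^{-1}$-eigenvector with value $1$ at the identity. Its value at $\left(\begin{smallmatrix}0&-1\\1&x\end{smallmatrix}\right)$ is $h_i(x)=\Psi_i^{-1}(x+\delta)$, with $i=1$ and $i=2$ respectively. The Jacquet integrals of these vectors are
\[W_1=\xi_2|\cdot|^{1/2}\,\widehat h_1,\qquad W_2=\xi_1|\cdot|^{1/2}\,\widehat h_2.\]
Both lie in the Kirillov model of $\pi$; in the special case this uses $\Psi_2\neq1$. So $W_i=c_iW$. By Plancherel's formula and \eqref{dt},
\[\pair{W_1}{W_2}=\int_Fh_1(x)h_2(-x)\,dx=\Psi_2(-1)\int_F\frac{dx}{|x^2-D|}\sim L(1,\tau)^{-1}.\]
For a principal series Plancherel's formula applies because the complex absolute value of $\xi_1/\xi_2$ is $|\cdot|^s$ with $|s|<\half$ \cite{GJ}, so that $h_i\in L^2$. In the special case apply it to $h_1$ and the compactly supported function $h_2-1$, noting that $\int h_1=0$.

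By \eqref{norm}, $c_1c_2\sim L(\half,\pi_E\ot\chi)^{-1}$. Lemma \ref{FT} now gives
\[2v_p(W)=\sum_{i=1,2}\big(\mu_p(\Psi_i)+v_p(L(0,\Psi_i))\big).\]
The $i$-th term is $0$ if $\Psi_i$ is unramified and $\mu_p(\Psi_i)$ otherwise, as required.

\emph{The supercuspidal case, step 1: multiplicity one modulo $\fm$.} The lattice $L=C_c^\infty(F^\x,R)$ is stable under $\GL_2(F)$ (cf.\ \cite{Vi}). Indeed, Whittaker functions have compact support modulo the centre and the unipotent subgroup. So the $R$-valued ones form a stable submodule of $L$ containing a function with value $1$ at $1$, and such a function generates $L$ under the Borel subgroup.

We use Gelfand's trick. Let $W',W''\in L/\fm L$ be $\chi^{-1}$-eigenvectors. The function $g\mapsto\pair{\pi(g)W'}{W''}$ is invariant under conjugation by $E^\x$. If $g=a+bJ$ with $a,b\in E$, then $g^*=a-\ol bJ$, and for $b\ne0$ this is the conjugate of $g$ by $\delta b$. Hence
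\[\pair{\pi(g)W'}{W''}=\pair{\pi(g)W''}{W'}\quad\text{for all }g.\]
For a compact open $U\subset F^\x$ and $c\in F^\x$, the operator $f(a)\mapsto\one_U(a)f(ac)$ agrees on $W',W''$ with a linear combination of upper triangular $\pi(g)$. It follows that $W'(ac)W''(a)=W''(ac)W'(a)$ for all $a,c$. So $W'$ and $W''$ are proportional.

\emph{Step 2: a congruence formula.} Let $T$ act on $L$ by $\chi(t)\pi(t)$. Its Sylow $p$-subgroup is cyclic of order $p^s$, where $s=-v_p(L(1,\tau))$. Let $\gamma$ be a generator. Let $\mathcal C$ be the group of characters $\rho$ of $T$ of $p$-power order, and let $\mathcal C^\pm$ be the subset where $\epsilon^*(\chi\rho)=\pm1$.

The vectors fixed by the prime-to-$p$ part of $T$ form a finite free direct summand $L_0$ of $L$. By step 1, $\gamma$ has a single Jordan block on $L_0/\fm L_0$. By Nakayama's lemma,
\[L_0\simeq R[X]/\big((X-1)Q(X)\big),\qquad Q(X)=\prod_{1\ne\rho\in\mathcal C^+}(X-\rho(\gamma)^{-1}).\]
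The projector $e$ onto the line of $W$ acts as $Q(X)/Q(1)$. So $\inf_{f\in L}v_p(ef)=-v_p(Q(1))$. On the other hand $ef=\pair fW\,W/\pair WW$, so this infimum is also $2v_p(W)-v_p\pair WW$. Now use \eqref{norm} and $\sum_{1\neq\rho\in\mathcal C}\mu_p(\rho)=s$. We get
\begin{equation}\label{cong}
2v_p(W)=v_p(L(\half,\pi_E\ot\chi))+\sum_{\rho\in\mathcal C^-}\mu_p(\rho).
\end{equation}

\emph{Step 3: the signs.} Suppose that $\pi_E$ is supercuspidal. Then the $L$-factor is $1$. Local constants of congruent Weil representations without inertia invariants are congruent \cite[Thm.\,6.5]{De1}, so $\mathcal C^-$ is empty. Hence $v_p(W)=0$.

Otherwise $\pi$ is induced from a character of $E^\x$, and $\Psi_i|_{F^\x}=\tau|\cdot|$. If $s=0$, this restriction is non-trivial modulo $\fm$, and both sides of the proposition vanish.

Let $s>0$. Then $E/F$ is unramified, $\Psi_i(\uf)=-q^{-1}\equiv1 \pmod p$, and $\Psi_1/\Psi_2$ is ramified. Each $\Psi_i\rho$ is an unramified twist of a character trivial on $F^\x$. By the theorem of Fr\"ohlich and Queyrut \cite{FQ}, the latter has root number $1$ for an additive character trivial on $F$. Writing $a(\cdot)$ for the conductor exponent, we obtain
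\[\epsilon^*(\chi\rho)=(-1)^{a(\Psi_1\rho)+a(\Psi_2\rho)}.\]
All $\rho\in\mathcal C$ are tame. There is $\rho_i\in\mathcal C$ with $\Psi_i\rho_i$ unramified exactly when $\mu_p(\Psi_i)>0$, and $\rho_1\ne\rho_2$ if both exist.

If both $\Psi_i$ are ramified, then the $L$-factor is $1$, the set $\mathcal C^-$ consists of these $\rho_i$, and $\mu_p(\rho_i)=\mu_p(\Psi_i)$. If one of them, say $\Psi_1$, is unramified, then $a(\Psi_2)$ is even and positive. Hence $\mu_v(\chi)=0$ and $\mathcal C^-=\mathcal C\smallsetminus\{1\}$, while the $L$-factor $(1+q^{-1})^{-1}$ has valuation $-s$. In both cases \eqref{cong} gives the result.
\end{proof}

We can now prove \eqref{bounds}. For almost all inert $v$, the vector $\pm W_v$ is the spherical vector with value $1$ at $1$. Its values at odd powers of $\uf$ are divisible by its value at $\uf$. So
\begin{equation}\label{good}
\mu_v^+=0,\qquad\mu_v^-=v_p(\Tr\rho_p(\pi)(\mathrm{Frob}_v)).
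\end{equation}
These numbers lie in a discrete set, so the minimum defining $\mu(\chi)$ exists. The lower bound in \eqref{bounds} is Proposition \ref{local}. For the upper bound, take the minimizing sign at every place. If the product of the signs is wrong, change the sign at a place where \eqref{good} holds with $\mu_v^-=\eta(\pi)$. Such a place exists by Chebotarev's theorem.

\subsection{The place $\fl$}\label{SSl}
Now let $v=\fl$, split or not. For large $j$, the image $T[j]$ of $1+\fl^j\delta$ is an open subgroup of $T$. For a finite order character $\phi$ of large conductor, let $N=N(\phi)$ be the least $j$ with $\phi(T[j])=1$. It differs from the conductor exponent by a constant. There is $a_\phi\in F^\x$ such that
\[\phi(1+y\delta)=\psi(-a_\phi Dy)\qquad(y\in\fl^{\lceil N/2\rceil}),\]
and it is unique modulo $1+\fl^{\lfloor N/2\rfloor}$. We define $\varepsilon(\phi)=\tau(a_\phi)$.

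Fix $c_0\ge1$ such that $\omega$ and $\tau$ are trivial on $1+\fl^{c_0}$, and let $c\ge c_0$. Put $g_n=\operatorname{diag}(\uf^n,\uf^{-n})$. Write $a_\phi=a_0\uf^{-2n}$ with $a_0$ of valuation $0$ or $1$, and put
\begin{equation}\label{Wl}
W^0=\one_{a_0(1+\fl^c)},\qquad W_\phi=\pi(g_n)W^0.
\end{equation}
For fixed $c$ there are finitely many possible $W^0$, and $n\to\infty$ as $N\to\infty$.

\begin{prop}\label{atl}
If $N$ is large in terms of $c$, then $W_\phi$ is a $(\chi\phi)^{-1}$-eigenvector for $1+\fl^{N-c}\delta$, and $P^\natural(W_\phi,\chi\phi)\sim L(1,\tau)^2$.
\end{prop}
\begin{proof}
The local $L$-factor is $1$ for large $N$. As $g_n^*=g_n^{-1}$, we must integrate $\chi\phi(t)\pair{\pi(g_n^{-1}tg_n)W^0}{W^0}$. We have
\[g_n^{-1}(1+y\delta)g_n=n(yD\uf^{-2n})\MX{1-y^2D}0{y\uf^{2n}}1.\]
Choose $j_0$, independent of $n$, such that for $y\in\fl^{j_0}$ the last matrix fixes $W^0$ and $\chi(1+y\delta)=1$. For these $y$, the element acts on $W^0(a)$ as multiplication by $\psi(ayD\uf^{-2n})$. On the support of $W^0$ this function is the constant $\phi(1+y\delta)^{-1}$ if $y\in\fl^{N-c}$, and has integral $0$ otherwise. So $T[j_0]$ contributes a unit times $\operatorname{vol}(T[N-c])\sim L(1,\tau)$.

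The rest of $T$ consists of elements $t=x+\delta$ with $x$ bounded. For them,
\[g_n^{-1}tg_n=\MX10z1\MX0{D\uf^{-2n}}{-\Nm(t)\uf^{2n}/D}0\MX10z1,\qquad z=x\uf^{2n}/D.\]
For large $n$ the outer matrices, which are self-adjoint, fix $W^0$. So the matrix coefficient depends only on $\Nm(t)$ modulo a fixed open subgroup of $O^\x$. Since $(x+\delta)(1+y\delta)=(1+xy)(x'+\delta)$ for some $x'$, its product with $\chi(t)$ is invariant under some $T[j_1]$ independent of $n$. Its integral against $\phi$ therefore vanishes once $N>j_1$.
\end{proof}

\section{Review of Hilbert modular forms}\label{S4}
\subsection{The Igusa tower}
Let $\mathcal I$ be the $p$-adic formal scheme over the Witt ring of $\FF$ which classifies the following data up to prime-to-$p$ isogeny: an abelian scheme $A$ of dimension $d$ with $O$-action, an $O$-linear prime-to-$p$ polarization, a symplectic basis of the prime-to-$p$ adelic Tate module, and an embedding $\mathcal D_F^{-1}\ot\boldsymbol\mu_{p^\infty}\hookrightarrow A$. Its special fibre is $I$. The group $\mathcal G=\SL_2(\A_f^{(p)})\x O_p^\x$ acts on the right. For $z\in I(\FF)$, let $A_z$ be the member of the isogeny class given by the standard lattice.

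We use the following facts. Since only ordinary abelian varieties occur, they do not require $p$ to be unramified in $F$.
\begin{itemize}
\item[(I1)] For small open compact $K\subset\mathcal G$, the quotient $X_K=I/K$ is a smooth irreducible variety of dimension $d$ with a universal abelian scheme, and $I\to X_K$ is a pro-\'etale Galois cover with group $K$ \cite[Thm.\,4.5]{DR}.
\item[(I2)] The deformations of $A_y$ are classified by homomorphisms $\mathbf q:T_pA_y\ot_{O_p}T_pA_y^t\to\widehat{\mathbb G}_m$. An $O$-linear endomorphism $\alpha$ lifts to a map between the deformations $\mathbf q,\mathbf q'$ if and only if $\mathbf q(a\ot\alpha^tb)=\mathbf q'(\alpha a\ot b)$ \cite[Thm.\,2.1]{Ka2}. The level structure identifies the source of $\mathbf q$ with $O_p$. So the completed local ring at $y$ is the ring of measures on $O_p$, and we write $f_y$ for the measure given by a function $f$. This identification is preserved by $\SL_2(\A_f^{(p)})$. An element of $O_p^\x$ changes it by some $[u]_*$, the push-forward along multiplication by a unit $u$.
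\item[(I3)] The algebra of continuous functions $h$ on $O_p$ acts on the structure sheaf by operators $\theta_h$ commuting with $\SL_2(\A_f^{(p)})$. We have $(\theta_hf)_y=h\cdot f_y$, and $\theta_h$ multiplies the $\beta$-th coefficient of a $q$-expansion by $h(\beta)$.
\end{itemize}
For linear $h$, the operators in (I3) are Katz's derivations \cite[\S2.6]{Ka1}, and their effect on $f_y$ is the main theorem of \cite{Ka2}. Binomial polynomials in them preserve every completed local ring, hence the structure sheaf. The general case follows by Mahler expansion. We write $\theta^m$ for the operator attached to $\beta\mapsto\beta^m$.

\subsection{The CM point}
Let $W=W_p\ot W^{(p)}$ be a finite Whittaker function of $\pi$ such that the Kirillov function $W_p$ is supported in $O_p^\x$. Let $\varphi_W$ be the cusp form attached to $W_k\ot W$. Its restriction to $\SL_2(\A)$ defines a function $f_W$ on $\mathcal I$, with coefficients in $\C_p$ and $q$-expansion
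\[\sum_{\beta\gg0}\beta^{k/2}W(\mathbf d(\beta))\,q^\beta.\]
We have $f_{\pi(g)W}(y)=f_W(yg)$ for $g\in\SL_2(\A_f^{(p)})$. By the $q$-expansion principle, the valuation of $f_W$ as a function on $\mathcal I$ is
\begin{equation}\label{qexp}
v_p(f_W)=\inf_{\beta\gg0}v_p(W(\mathbf d(\beta))).
\end{equation}
In particular this number is invariant under $\SL_2(\A_f^{(p)})$.

Let $\mathbf x$ be the CM point $[\delta,\varsigma_p]$. It is the canonical lift of its reduction $x\in I(\FF)$. We have $\End_O(A_x)\ot\Q=E$, and the matrices by which this algebra acts on the level structure form our subalgebra $E\subset M_2(F)$. Katz's comparison of differential operators (\cite[\S2.6]{Ka1}; see \cite[\S5.1 and the proof of Thm.\,5.6]{Hs}) gives
\begin{equation}\label{katz}
\int_{O_p}\beta^m\,d(f_W)_x=\theta^mf_W(\mathbf x)=\Omega_m\cdot\widetilde V_+^m\varphi_W(\varsigma_\infty\varsigma_p),\qquad\Omega_m=\frac{(\Omega_p/\Omega_E)^{k+2m}}{(\im\delta)^{k/2+m}}.
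\end{equation}

\section{Hecke-stable subvarieties}\label{S5}
\subsection{Monodromy}
Fix a prime $\fl\mid\ell$ with $\ell\ne p$ and a small group $K=K_\fl\x K^\fl$, and put $X=X_K$. For a closed subset $Y\subset I^r$, let $Y_0$ be its image in $X^r$, which is closed. Put $\dim Y=\dim Y_0$. This dimension is invariant under $\mathcal G^r$.

Let $Z\subset I^r$ be closed and irreducible, and let $A_1,\dots,A_r$ be the universal abelian schemes over $Z_0$. The stabilizer of $Z$ in $K^r$ is the geometric monodromy group at the generic point of $Z_0$. Let $\fh(Z)\subset\fsl_2(F\ot\Q_\ell)^r$ be the Lie algebra of its $\ell$-component. It is normalized by the stabilizer of $Z$ in $\mathcal G^r$. It is semisimple by \cite[1.3.9, 3.4.12]{De2}, since $Z_0$ is defined over a finite field. Let $\fh_i\subset\fsl_2(F_\fl)$ and $\fh_{ij}\subset\fsl_2(F_\fl)^2$ be its projections.

For abelian varieties $A,A'$ over a finitely generated field of odd characteristic $p$, the theorems of Zarhin \cite{Za} and de Jong \cite[Thm.\,2.6]{dJ} give
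\begin{gather}
\Hom_O(A,A')\ot_OF_\fl=\Hom_{F_\fl[\mathrm{Gal}]}(V_\fl A,V_\fl A'),\label{tate}\\
\End(A)\ot\Z_p=\End(A[p^\infty]).\label{dJ}
\end{gather}
A non-zero $O$-linear map between two of our abelian varieties is an isogeny. Indeed, the polarization forces the Tate module of an $O$-stable abelian subvariety to have even rank over $O\ot\Z_\ell$.

\begin{lm}\label{isog}
(1) If $\fh_i=0$, then the $i$-th projection of $Z_0$ is a point.

(2) If $\fh_{ij}$ is the graph of an $F_\fl$-linear automorphism of $\fsl_2(F_\fl)$, then $A_i$ and $A_j$ are $O$-isogenous over a finite extension of $\FF(Z_0)$.
\end{lm}
\begin{proof}
(1) Pass to a finite cover of a smooth open subset, defined over a finite field, on which $V_\fl A_i$ is geometrically trivial and which has a rational point $z$. Then $V_\fl A_i\simeq V_\fl A_{i,z}$ as Galois modules. By \eqref{tate}, the geometric generic fibre of $A_i$ is a quotient of the constant ordinary variety $A_{i,z}$. All finite subgroup schemes of the latter are defined over $\FF$. So the generic fibre, with its additional structures, is defined over $\FF$.

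(2) The automorphism is conjugation by an element of $\GL_2(F_\fl)$. So after a finite extension, the geometrically equivariant maps $V_\fl A_i\to V_\fl A_j$ form a line spanned by an isomorphism. Both determinants are the cyclotomic character. Hence the arithmetic Galois group acts on this line through $\pm1$. Make a quadratic extension and apply \eqref{tate}.
\end{proof}

\begin{lm}\label{unip}
Let $Y\subset I^r$ be closed and stable under $n(F_\fl)$, and let $Z\subset Y$ be closed and irreducible with $\dim Z=\dim Y$.
\begin{enumerate}
\item The stabilizer of $Z$ in $(\SL_2(F_\fl)\x K^\fl)^r$ has unbounded image in each factor $\SL_2(F_\fl)$.
\item If all $\fh_i\ne0$, then $\fh(Z)$ contains an $F_\fl$-subalgebra of $\fsl_2(F_\fl)^r$ which surjects onto each factor and equals the projection of $\fh(Z)$ to $\fsl_2(F_\fl)^r$.
\end{enumerate}
\end{lm}
\begin{proof}
Each $Zn(u)$ lies over one of the finitely many components of $Y_0$ of maximal dimension. So these translates lie in finitely many $K^r$-orbits. Hence there are $u_1,\dots,u_s$ such that every $n(u)$ can be written
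\[n(u)=s_u\,n(u_j)\,\kappa,\qquad Zs_u=Z,\quad\kappa\in K^r.\]
This proves (1).

Put $\fh=\fh(Z)$, and let $\xi$ generate its top exterior power. Each $s_u$ preserves the Killing form of $\fh$, so it sends $\xi$ to $\pm\xi$. Therefore $u\mapsto\operatorname{Ad}(n(u))^{-1}\xi$ is bounded. It is a polynomial map on the $\Q_\ell$-vector space $F_\fl$, so it is constant. Thus each $e\in\operatorname{Lie}n(F_\fl)$ normalizes $\fh$.

Derivations of $\fh$ are inner, so $e-e'$ centralizes $\fh$ for some $e'\in\fh$. A non-zero semisimple subalgebra of $\fsl_2(F_\fl)$ has trivial centralizer. Hence the $\fl$-component of $e-e'$ vanishes. The component of $e'$ away from $\fl$ is central in a semisimple quotient of $\fh$, so it vanishes too. Thus $e\in\fh$.

Let $\fh'$ be the largest $F_\fl$-subspace of $\fsl_2(F_\fl)^r$ contained in $\fh$. It is an ideal of $\fh$ containing $\operatorname{Lie}n(F_\fl)$. Being semisimple, it surjects onto each factor. The complementary ideal centralizes $\fh'$, so its $\fl$-component is zero.
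\end{proof}

\subsection{Hecke orbits at one prime}
\begin{prop}\label{orbit}
For every $y\in I(\FF)$, the orbit $y\SL_2(F_\fl)$ is Zariski dense in $I$.
\end{prop}
\begin{proof}
Let $Y$ be the reduced closure of the orbit, and let $e=\dim Y$. We must show that $e=d$.

\emph{Step 1: monodromy.} The self-quasi-isogenies of the ordinary variety $A_y$ lie in a torus, and a torus is not cocompact in $\SL_2(F_\fl)$. So the orbit has infinite image in $X$, and $e>0$. Choose an irreducible $Z\subset Y$ of dimension $e$, and a model of $Z_0\subset Y_0\subset X$ over a finite field $\mathbb F_q$. By Lemmas \ref{isog}(1) and \ref{unip}(2), the $\ell$-adic monodromy group of the universal $A$ over $Z_0$ contains an open subgroup of $\SL_2(F_\fl)\x\{1\}$.

\emph{Step 2: linearity.} Let $Y'$ be the image of $Y$ at a finite level $K'=K'_\fl\x K'^\fl\subset K$. Its preimage in $I$ is $\SL_2(F_\fl)$-stable, so the completed local rings of $Y'$ at the points of the orbit are all isomorphic. These points are dense. Hence $Y'$ is equidimensional of dimension $e$ and smooth at each of them. In particular $Y'$ and $Y_0$ have the same completion at $y$. So the ideal of $Y$ generates in $\FF[[O_p]]$ the ideal $\mathcal J$ of $Y_0$.

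Let $\mathcal D$ be the space of locally constant functions $O_p\to\FF$ annihilated by $\mathcal J$. It contains $1$ and is invariant under translation. By (I2), we obtain the same space at every point of the orbit. Let $h\in\mathcal D$, and let $f$ be a local section of the ideal of $Y$. Then $\theta_hf$ vanishes on the orbit, and so on $Y$. Thus $\theta_h$ preserves the ideal of $Y$. Since $\theta_{hh'}=\theta_h\theta_{h'}$, it follows that $\mathcal D$ is an algebra.

Consequently $\mathcal D$ is the algebra of locally constant functions on $O_p/H$ for a closed subgroup $H$, and $\FF[[O_p]]/\mathcal J=\FF[[O_p/H]]$. This ring is regular of dimension $e$, so $O_p/H\simeq\Z_p^e$.

Now let $z$ be any point of $Y(\FF)$. The ideal of $Y$ is stable under $\theta_h$ for $h\in\mathcal D$, so its expansions at $z$ map to zero in $\FF[[O_p/H]]$. If $Y_0$ is smooth at $z$, comparing dimensions gives
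\begin{equation}\label{linear}
\widehat{\mathcal O}_{Y_0,z}=\FF[[O_p/H]].
\end{equation}

\emph{Step 3: $H$ is an ideal.} Let $\mathcal B$ be the subalgebra of $F\ot\Q_p$ preserving $H\ot\Q$. Let $z$ be a closed point of the model of $Z_0$ at which $Y_0$ is smooth. Let $q_z$ be its residue cardinality, $a_z\in F$ the trace of Frobenius, and $u_z\in O_p^\x$ the unit root. By \eqref{linear}, $H$ is the kernel of the Serre-Tate parameter on $\widehat{\mathcal O}_{Y_0,z}$. This kernel is stable under Frobenius, which acts on $T_pA_z\ot T_pA_z^t$ by $u_z^2$. So $u_z^{\pm2}\in\mathcal B$, and
\[a_z^2=u_z^2+2q_z+q_z^2u_z^{-2}\in\mathcal B.\]

Let $F_0\subset F$ be the field generated by the $a_z^2$. By Chebotarev's theorem, $\Tr(g)^2-4\in F_0\ot\Q_\ell$ for all $g$ in the $\ell$-adic monodromy group. By step 1, $F_0\ot\Q_\ell$ then contains the ideal $F_\fl\x\{0\}$ of $F\ot\Q_\ell$. As $F\ot\Q_\ell$ is free of rank $[F:F_0]$ over $F_0\ot\Q_\ell$, this forces $F_0=F$. Hence $\mathcal B=F\ot\Q_p$. Since $H$ is saturated, it is a product of factors $O_v$ with $v|p$.

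\emph{Step 4: $H=0$.} Suppose that $H\supset O_v$. Then the connected-\'etale sequence of $A[v^\infty]$ splits over the ring \eqref{linear}. Such a splitting is unique over a reduced base, and the fraction field of this ring is separable over $\mathbb F_q(Z_0)$. So the splitting descends to $\mathbb F_q(Z_0)$. By \eqref{dJ}, $\End_O(A)\ot\Q\ne F$. But \eqref{tate} and step 1 give $\End_O(A)\ot_OF_\fl=F_\fl$. This contradiction shows that $H=0$ and $e=d$.
\end{proof}

\begin{cor}\label{full}
Let $Z\subset I^r$ be closed and irreducible. Suppose that:
\begin{enumerate}
\item the projection of $\fh(Z)$ to $\fsl_2(F_\fl)^r$ is an $F_\fl$-subalgebra surjecting onto each factor;
\item no two of the $A_i$ are $O$-isogenous at the geometric generic point of $Z_0$;
\item the stabilizer of $Z$ in $(\SL_2(F_\fl)\x K^\fl)^r$ is unbounded in each factor $\SL_2(F_\fl)$.
\end{enumerate}
Then $Z=I^r$.
\end{cor}
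\begin{proof}
By Goursat's lemma and Lemma \ref{isog}(2), the algebra in (1) surjects onto every pair of factors. So it is all of $\fsl_2(F_\fl)^r$. The image $S\subset\SL_2(F_\fl)^r$ of the stabilizer in (3) is therefore open.

An open unbounded subgroup of $\SL_2(F_\fl)$ is the whole group, by a theorem of Tits \cite{Pr}. So $S$ surjects onto each factor. Its intersection with that factor is then open and normal, hence everything. Thus $S=\SL_2(F_\fl)^r$, and the closed set $ZK^r$ contains an $\SL_2(F_\fl)^r$-orbit. Proposition \ref{orbit} gives $Z_0=X^r$. As $I^r$ is irreducible, $Z=I^r$.
\end{proof}

\subsection{Proof of Theorem \ref{D}}
Suppose that the theorem fails for $Y$. Then there are points $z^\nu$ with $z^\nu n(\fl^{-\nu}O_\fl)\subset Y$ such that, as $\nu\to\infty$:
\begin{itemize}
\item[(a)] each $A_{z_i^\nu}$ eventually leaves every finite set;
\item[(b)] for $i\ne j$, the least degree of an $O$-isogeny $A_{z_i^\nu}\to A_{z_j^\nu}$ tends to infinity.
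\end{itemize}
Translation by $n(u)$ with $u$ bounded changes these varieties by $\ell$-power isogenies of bounded degree. So if $M_\nu\le\nu$ tends to infinity slowly enough, (a) and (b) hold uniformly on the sets $\Xi_\nu=z^\nu n(\fl^{-M_\nu}O_\fl)$.

Let $Y^j$ be the closure of $\bigcup_{\nu\ge j}\Xi_\nu$, and put $Y^\infty=\bigcap_jY^j\subset Y$. Each $n(u)$ preserves $Y^j$ for large $j$, so $Y^\infty$ is stable under $n(F_\fl)$. The decreasing closed sets $Y_0^j\subset X^r$ stabilize. Their limit is $Y_0^\infty$, because the fibres of $I^r\to X^r$ are compact.

Choose an irreducible $Z\subset Y^\infty$ of maximal dimension. Then $Z_0$ is a component of $Y_0^j$ for all large $j$. So every dense open subset of $Z_0$ meets the image of $\Xi_\nu$ for infinitely many $\nu$.

By (a), no projection of $Z_0$ is a point. Lemmas \ref{isog}(1) and \ref{unip} give conditions (1) and (3) of Corollary \ref{full}. An isogeny at the geometric generic point would specialize, with fixed degree, at all points of a dense open subset. This is excluded by (b), so condition (2) holds as well. Hence $I^r=Z\subset Y$, a contradiction.\qed

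\subsection{Two consequences for CM points}
\begin{cor}\label{CM}
Let $s_1,\dots,s_r$ be prime-to-$p$ finite ideles of $E$ of norm one whose $\fl$-components are distinct modulo $E^\x F_\fl^\x$. Let $Y\subsetneq I^r$ be closed. There is $M$ such that, for every large $n$, some point $(x\,s_i\,g_n\,n(u))_i$ with $u\in\fl^{-M}O_\fl$ lies outside $Y$.
\end{cor}
\begin{proof}
Put $A_{i,n}=A_{xs_ig_n}$. If $\beta=a+b\delta\in E_\fl$ and $g_n^{-1}\beta g_n$ preserves the standard lattice, then $v_\fl(b)\ge2n-C$ for a constant $C$. So the conductor of $\End_O(A_{i,n})$ tends to infinity, and $A_{i,n}$ leaves every finite set.

Suppose that there are isogenies $A_{i,n}\to A_{j,n}$ of bounded degree for infinitely many $n$. They are given by elements $\alpha_n\in E^\x$ whose divisors away from $\fl$ lie in a finite set. At $\fl$, the element $\beta_n=\alpha_ns_i/s_j=a_n+b_n\delta$ has norm of bounded valuation, and $v_\fl(b_n)\ge2n-C$. So $v_\fl(a_n)$ is bounded and $b_n/a_n\to0$. Hence the divisors of the $\alpha_n$ lie in a finite set.

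As $[\mathcal O_E^\x:O^\x]<\infty$, we may assume that $\alpha_n$ is constant modulo $O^\x$. Then $b_n/a_n$ is constant, so it is zero. Thus $(s_i/s_j)_\fl\in E^\x F_\fl^\x$ and $i=j$. Now apply Theorem \ref{D}.
\end{proof}

\begin{thm}\label{indep}
Let $u_1,\dots,u_r\in O_p^\x$ be distinct modulo $\mathcal E$, and let $f_1,\dots,f_r$ be functions on $I$. If $\sum_i[u_i]_*(f_i)_x=0$, then every $f_i$ is constant.
\end{thm}
\begin{proof}
The maps $f\mapsto[u_i]_*f_x$ define a morphism $\operatorname{Spec}\FF[[O_p]]\to I^r$. Let $Z$ be the closure of its image. The function $\sum f_i(z_i)$ vanishes on $Z$, so it suffices to show that $Z=I^r$. We apply Corollary \ref{full} with a prime $\fl=\mathfrak L\ol{\mathfrak L}$ of degree one which splits in $E$.

Each projection of $Z_0$ is dominant. So $\fh_i$ is non-zero and semisimple, and equals $\fsl_2(\Q_\ell)$. This is (1).

Take $\alpha\in E$ of norm one whose divisor is a non-zero multiple of $\mathfrak L-\ol{\mathfrak L}$. As a quasi-isogeny of $A_x$, it gives an element $g=(\alpha^{(p)},u)\in\mathcal G$ fixing $x$. By (I2), $g$ acts on $\FF[[O_p]]$ by some $[u']_*$, which commutes with all $[u_i]_*$. So $(g,\dots,g)$ stabilizes $Z$. A power of $g$ lies in $\SL_2(F_\fl)\x K^\fl$ and generates an unbounded group. This is (3).

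An $O$-isogeny $A_i\to A_j$ at the geometric generic point is defined over $\FF(Z)$, because all $\ell$-power torsion is. It therefore gives an isogeny over the fraction field of the normal ring $\FF[[O_p]]$, and this extends over the ring. Its reduction is an element $\alpha\in E^\x$. The maps $\alpha$ and $\alpha^t$ act on the $p$-adic Tate modules through the components of $\alpha$ at $\Sg_p$ and $\ol\Sg_p$, in some order. By (I2), $u_i/u_j$ is the ratio of these components, and so lies in $\mathcal E$. Hence $i=j$. This is (2).
\end{proof}

\section{Anticyclotomic $p$-adic Rankin-Selberg $L$-functions}\label{S6}
\subsection{Toric forms}
Let $\chi$ be critical of weight $m$. Let $W=\ot W_v$, where $W_v$ is the normalized toric vector at non-split $v$, is $\pi(\varsigma_v)W_v^\flat$ at split $v\nmid p$, and is $W_v^\flat$ at $v|p$. For a prime-to-$p$ finite idele $b$ of $E$ and for $t\in\A_E^\x$, put
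\begin{equation}\label{Phi}
f_b=f_{\pi(b)W},\qquad\Phi(t)=\Omega_m\,\chi(t)\,\widetilde V_+^m\varphi_W(t\varsigma_\infty\varsigma_p).
\end{equation}
Then $\Phi$ is a function on $T(F)\backslash T(\A)/T_\infty T^0$. By \eqref{katz}, $\Phi(b)=\chi(b)\,\theta^mf_b(\mathbf x)$.

\begin{lm}\label{content}
We have $\min_bv_p(f_b)=\mu(\chi)$. If $W_\fl$ is replaced by the vector $W^0$ of \eqref{Wl}, and $b$ is required to have trivial $\fl$-component, then the minimum is $\mu^\fl(\chi,\tau_\fl(a_0))$.
\end{lm}
\begin{proof}
At the non-split places, and at $\fl$ in the second case, put $\varsigma_v=1$ and $W_v^\flat=W_v$. Let $\varsigma$ be the product of the $\varsigma_v$ over the finite $v\nmid p$, and put $a_b=\Nm(b)\det\varsigma$. Then $b\varsigma\in\SL_2(\A_f^{(p)})\,\mathbf d(a_b)$. By \eqref{qexp},
\[v_p(f_b)=\inf_\beta\sum_{v\nmid p}v_p\big(W_v^\flat(\beta a_{b,v})\big),\]
where $\beta$ runs over the totally positive elements of $F$ which are units above $p$.

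By class field theory and weak approximation, the ideles $\beta a_b$ form a dense subset of the kernel of $\tau$ on $(\A_f^{(p)})^\x$. So we are minimizing the sum over this kernel. Each split place has minimum $0$ and imposes no sign. The other places contribute $\mu_v^{\varepsilon_v}$, subject to the stated condition on the signs.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Take $\chi=\lambda$ and put $\nu_b=(f_b)_x$. By (I3), this measure is supported in $O_p^\x$.

We claim that $\nu_b$ is invariant under $\boldsymbol\mu_E\subset O_p^\x$. Let $\rho$ be a finite order character of $O_p^\x$, and define $\Phi_\rho$ by \eqref{Phi} with $W_p$ replaced by $\rho W_p$. Then $\lambda(b)\int\rho\,d\nu_b=\Phi_\rho(b)$. The function $\Phi_\rho$ is invariant under $T(F)$ and transforms under $T_\infty T^0$ by $\rho(t_p)$. So it vanishes unless $\rho$ is trivial on $\boldsymbol\mu_E$. This proves the claim.

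Let $\mathfrak B$ be a set of prime-to-$p$ ideles representing $T(F)\backslash T(\A_f)/T^0$. Define a measure $\cP$ on $\Gamma^-$ by
\[\int h\,d\cP=\frac1{w_E}\sum_{b\in\mathfrak B}\lambda(b)\int_{O_p^\x}h(\rec(bu^{-1}))\,d\nu_b(u).\]
The map $\rec:O_p^\x\to\Gamma^-$ has finite kernel and open image. For $\gamma\in\Gamma^-$, the pull-back of $\cP$ along the local homeomorphism $u\mapsto\gamma\rec(u)^{-1}$ is
\begin{equation}\label{Pg}
\cP_\gamma=\sum_{(b,u)}\lambda(b)\,[u^{-1}]_*\nu_b.
\end{equation}
Here $(b,u)$ runs over the pairs in $\mathfrak B\x O_p^\x/\boldsymbol\mu_E$ with $\rec(bu^{-1})=\gamma$. The factor $1/w_E$ has cancelled by the claim. By Lemma \ref{content} and \eqref{bounds}, all values of $\cP$ have valuation at least $\mu(\lambda)\ge0$. In particular $\cP\in\Lambda$.

Let $\phi$ be as in the theorem. It is trivial at the finite non-split places and unramified outside $p$, and $\widehat\phi(\rec u)^{-1}=\phi(u)^{-1}u^m$ for $u\in O_p^\x$. So the test vectors for $\lambda$ and $\lambda\phi$ agree at the finite places away from $p$. Let $\Phi$ be the function \eqref{Phi} for $\lambda\phi$. By \eqref{katz},
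\[\widehat\phi(\cP)=\frac1{w_E}\sum_{b\in\mathfrak B}\Phi(b)=\operatorname{vol}(T_\infty T^0)^{-1}\int_{T(F)\backslash T(\A)}\Phi(t)\,dt.\]
Square this and apply \eqref{Wald} and (W1)--(W3). The factors $\operatorname{vol}(T_p^0)^2$ cancel, and we obtain
\[\widehat\phi(\cP)^2=C\,\widehat\phi(\gamma_0)\,\Omega_p^{2(k+2m)}\La(\lambda\phi),\]
with $C\in R^\x$ and $\gamma_0\in\Gamma^-$ independent of $\phi$. As $p$ is odd, we may put $\cP_\Sg(\pi,\lambda)=C^{-1/2}\gamma_0^{-1/2}\cP$.\qed

\section{The $\mu$-invariant of $p$-adic $L$-functions}\label{S7}
\begin{proof}[Proof of Theorem \ref{B}]
We have seen that the $\mu$-invariant of $\cP$ is at least $\mu=\mu(\lambda)$, so we may assume that $\mu$ is finite. By Lemma \ref{content}, we may choose $\mathfrak B$ to contain an idele $b_0$ with $v_p(f_{b_0})=\mu$. Take $\gamma=\rec(b_0)$ in \eqref{Pg}.

The units $u$ occurring in that sum are distinct modulo $\mathcal E$. Indeed, suppose that $(b,u)$ and $(b',u')$ occur and $u/u'=\alpha_p$ with $\alpha\in T(F)$. Then the prime-to-$p$ idele $\alpha^{(p)}b/b'$ is trivial in $\Gamma^-$. By Lemma \ref{tors} it lies in $T^0$. As $\alpha_p\in T_p^0$, we get $b=b'$ and $\alpha\in\boldsymbol\mu_E$.

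Suppose that $p^{-\mu}\cP_\gamma\equiv0\pmod\fm$. By Theorem \ref{indep}, the reduction of $p^{-\mu}f_{b_0}$ is constant. This is impossible, since its $q$-expansion is non-zero and has no constant term.
\end{proof}

\section{Non-vanishing of central $L$-values with anticyclotomic twists}\label{S8}
\subsection{The period sums}
Put $G=G_{\{\fl\}}$ and let $\Delta$ be its torsion subgroup, so that $G/\Delta=\Gamma_\fl$. Fix $c\ge c_0$. Let $\phi\in\mathfrak X_\fl$ with $N=N(\phi)$ large, and let $W^0$ and $n$ be as in \eqref{Wl}. Put $\mu=\mu^\fl(\chi,\varepsilon(\phi))$. Define $f_b$ by \eqref{Phi} using $W^0$ at $\fl$, and define $\Phi$ using $W_\phi$ at $\fl$.

The function $\Phi$ lives on $G$. By Proposition \ref{atl}, $\phi\Phi$ is invariant under $T[N-c]$. Put
\[S(\phi)=\sum_{t\in G/T[N-c]}\phi(t)\Phi(t).\]
For large $N$, the group $T[N-c]\prod_{v\ne\fl}T_v^0$ meets $T(F)$ trivially. Hence the integral of $\phi\Phi$ over $T(F)\backslash T(\A)$ is a unit times $\operatorname{vol}(T_p^0)L(1,\tau_\fl)S(\phi)$. By \eqref{Wald}, (W1)--(W3) and Proposition \ref{atl},
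\begin{equation}\label{S}
S(\phi)^2\sim\La(\chi\phi).
\end{equation}

Choose a finite set $\mathfrak B$ of ideles prime to $p\fl$ which surjects onto $G/G^2$. Since $t^2=t/\ol t$ in $T$, every element of $G$ has the form $bs$, with $b\in\mathfrak B$ and $s$ a prime-to-$p$ idele of norm one. By \eqref{katz},
\begin{equation}\label{values}
\Phi(bs)=\chi(bs)\,\theta^mf_b(\mathbf x\,s\,g_n).
\end{equation}
Lemma \ref{content} gives $v_p(\Phi)\ge\mu$. With \eqref{S}, this proves Theorem \ref{C}(1).

If $\mu=\infty$, equality in \eqref{ineq} is automatic. Otherwise, let $\ol f_b$, $\ol\Phi$ and $\ol S$ be the reductions modulo $\fm$ of $p^{-\mu}\theta^mf_b$, $p^{-\mu}\Phi$ and $p^{-\mu}S$. Call $\phi$ \emph{exceptional} if \eqref{ineq} is strict, that is, if $\ol S(\phi)=0$. By \eqref{S}, this notion does not depend on $c$.

\subsection{Proof of Theorem \ref{C}(2)}
We may assume that $c\ge c_0$. Suppose that for infinitely many $\phi$, all the characters $\phi\rho$ with $\rho\in\mathfrak X_\fl$ trivial on $T[N-c]$ are exceptional. After passing to a subsequence, $W^0$ is fixed and $n\to\infty$. By Lemma \ref{content}, we may assume that $\mathfrak B$ contains some $b_0$ with $v_p(f_{b_0})=\mu$. The $q$-expansion of $f_{b_0}$ is supported on $p$-adic units, so $\ol f_{b_0}$ is not constant.

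All the characters $\phi\rho$ have the same test vector $W_\phi$. Their number is a power of $\ell$, which is invertible in $\FF$. Fourier inversion therefore gives
\begin{equation}\label{rel}
\sum_{e\in\Delta}\ol\Phi(et)=0\qquad(t\in G).
\end{equation}
Write the elements of $\Delta b_0$ as $b_is_i$ for $1\le i\le r$, with $(b_1,s_1)=(b_0,1)$. If $(s_i/s_j)_\fl\in E^\x F_\fl^\x$, then the torsion class $b_is_i/b_js_j$ has a representative with trivial $\fl$-component. So $i=j$ by Lemma \ref{tors}. Thus Corollary \ref{CM} applies to the $s_i$.

For $u\in F_\fl$ put $y=u\uf^{2n}/2D$ and $s=(1+y\delta)/(1-y\delta)\in E_\fl$. As $n\to\infty$ we have $s\to1$ and $g_n^{-1}sg_n\to n(u)$, uniformly for bounded $u$. Take $t=b_0s$ in \eqref{rel} and use \eqref{values}. For every $M$ and all large $n$ in our sequence, we get
\[\sum_{i=1}^r\chi(b_is_i)\,\ol f_{b_i}(x\,s_i\,g_n\,n(u))=0\qquad(u\in\fl^{-M}O_\fl).\]
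By Corollary \ref{CM}, the function $\sum_i\chi(b_is_i)\ol f_{b_i}(z_i)$ vanishes on all of $I^r$. So $\ol f_{b_0}$ is constant, a contradiction.\qed

\subsection{Proof of Theorem \ref{C}(3)}
First take $c=c_0$. Only finitely many functions $\ol f_b$ occur as $\phi$ varies. They live on some $X_K$, with $K$ of principal level $N_0$ away from $p$. Choose a power $q_0$ of $p$ with $q_0\equiv1\pmod{N_0\ell^{c_0+2}}$, and put $q=q_0^2$. We may assume that $X_K$, the point $x$, the $\ol f_b$, and the reduction of $\chi$ on prime-to-$p$ ideles are all defined over $\mathbb F_q$.

The $q$-Frobenius acts on the prime-to-$p$ level structure of $A_x$ by an element $\alpha\in E$ of norm $q$. The scalar $q_0$ acts trivially at level $N_0$. So with $s_0=(\alpha/q_0)^{(p)}$, which has norm one, Frobenius sends the point $xg$ of $X_K$ to $xs_0g$ for every $g\in\SL_2(\A_f^{(p)})$. By \eqref{values},
\[\ol\Phi(t)^q=\chi(s_0)^{-1}\,\ol\Phi(ts_0).\]
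Since $a_{\phi^q}=qa_\phi$, the characters $\phi$ and $\phi^q$ have the same test vector. Hence $\ol S(\phi)^q$ is a non-zero multiple of $\ol S(\phi^q)$. Thus if $\phi$ is exceptional, so are all the $\phi^{q^j}$.

Let $\ell^c$ be the exact power of $\ell$ dividing $q-1$. The $\phi^{q^j}$ are precisely the products of $\phi$ with the powers of $\phi^{\ell^c}$. Now assume that $F_\fl=\Q_\ell$. Then $\Gamma_\fl\simeq\Z_\ell$, and for large $N$ the powers of $\phi^{\ell^c}$ are all the characters of $\Gamma_\fl$ trivial on $T[N-c]$. By part (2) for this $c$, only finitely many $\phi$ are exceptional.\qed

\subsection{A counterexample in degree two}
Let $F=\Q(\sqrt2)$, $E_0=\Q(\sqrt{-5})$ and $E=FE_0$. Take $p=7$, $\fl=3O$, and $\Sg$ induced from $E_0$. Then (ord) holds and $[F_\fl:\Q_3]=2$. Let $\pi_0$ correspond to the newform of weight $2$ and level $11$. Let $\chi_0$ be an unramified Hecke character of $E_0$, trivial on $\A_\Q^\x$, with infinite component $z/\ol z$. Let $\pi$ be the base change of $\pi_0$ to $F$, and put $\chi=\chi_0\circ\Nm_{E/E_0}$.

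The prime $11O$ splits in $E$, so Hypothesis A holds. All $\mu_v(\chi)$ vanish. The prime $5O$ ramifies in $E$, so $\eta(\pi)=0$. Thus $\mu^\fl(\chi,\pm1)=0$.

Let $\phi_0$ be a finite order character of the anticyclotomic $\Z_3$-extension of $E_0$, and put $\phi=\phi_0\circ\Nm_{E/E_0}\in\mathfrak X_\fl$. The prime $11$ is inert in $E_0$. So the local sign of $(\pi_0,\chi_0\phi_0)$ is $-1$ at $11$ and $+1$ at every other place, and $L(\half,\pi_{0,E_0}\ot\chi_0\phi_0)=0$. This $L$-function is a factor of $L(s,\pi_E\ot\chi\phi)$, and the other factor is entire. Hence $\La(\chi\phi)=0$ for infinitely many $\phi$. This completes the proof of Theorem \ref{C}.

\begin{Remark}
Part (2) implies that equality holds on a Zariski dense set in every degree. Otherwise, by Laurent's theorem \cite{La}, this set would lie in a finite union of sets $\{\phi:\phi(\gamma_i)=1\}$ with $\gamma_i\ne1$. Take $\phi$ of large order factoring through a quotient $\Z_\ell$ of $\Gamma_\fl$ in which no $\gamma_i$ dies. For large $c$, every $\phi'$ as in (2) avoids that union. We do not know whether the exceptional set can also be Zariski dense.
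\end{Remark}

\begin{Remark}
In \cite[Thm.\,C]{Hs}, $\pi$ and $\chi$ are unramified above $p$ and the multiplier $E_{\Sg_p}$ is omitted. In that case
\[E_{\Sg_p}(\pi,\chi\phi)=\prod_{w\in\ol\Sg_p}Q_w(\phi(\uf_w))^2,\]
where the Hecke polynomials $Q_w$ have constant term $1$ and coefficients in $R$, by the integrality of normalized Hecke eigenvalues. Each $\uf_w$ has infinite order in $\Gamma_\fl$ by Lemma \ref{tors}. So in degree one the multiplier is a unit for all but finitely many $\phi$, and Theorem \ref{C}(3) also holds with the multiplier omitted.
\end{Remark}

\end{document}
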